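# Time almost periodic vortex patches near the Kirchhoff ellipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simply connected vortex patches of the planar Euler equations that are almost periodic in time, with infinitely many rationally independent frequencies. They have analytic boundaries and fill invariant tori homeomorphic to $\mathbb T^{\mathbb N}$. These tori accumulate on analytic quasi-periodic patches bifurcating from the Kirchhoff ellipses, for a set of aspect ratios of asymptotically full measure. This extends the theorem of Berti, Hassainia and Masmoudi from finitely to infinitely many frequencies, and from Sobolev to analytic regularity. The main obstacle is that the normal frequencies are affine in the wave number up to exponentially small errors. We overcome it by a KAM scheme in Lagrangian variables which tolerates exact second order resonances, and by an explicit formula for the nonlinear frequency shift of a short wave on a quasi-periodic patch.

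## 1. Introduction and main result

The vorticity $\boldsymbol w$ of an ideal incompressible fluid in the plane solves
$$
\partial_t\boldsymbol w+u\cdot\nabla \boldsymbol w=0,\qquad u=\nabla^\perp\Delta^{-1}\boldsymbol w. \tag{1.1}
$$
By Yudovich's theorem [Yu], a bounded and compactly supported initial vorticity generates a unique global solution. If it is the indicator function of a domain, it remains so, and the solution is called a *vortex patch*. The classical examples are Kirchhoff's ellipses: the ellipse $D_\gamma$ with semi-axes $\gamma^{\pm1/2}$, $\gamma>1$, rotates rigidly with angular velocity $\Omega_\gamma=\gamma/(1+\gamma)^2$.

Berti, Hassainia and Masmoudi [BHM] proved that, for most $\gamma$, any finite number of linear oscillations of the ellipse can be continued to a quasi-periodic patch of Sobolev regularity. Their smallness condition depends on the number of frequencies, so one cannot let that number tend to infinity. The purpose of this paper is to reach infinitely many frequencies.

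**Theorem 1.1 (Almost periodic vortex patches).** *There are simply connected vortex patch solutions of (1.1), with analytic boundary and arbitrarily close to Kirchhoff ellipses, which are almost periodic in time and are not quasi-periodic in any uniformly rotating frame.*

The precise version is Theorem 1.2. To our knowledge it is the first result of this kind for vortex patches.

We excite one new mode at a time. On each intermediate torus the high normal frequencies have the form $nm-\frac12+r_n$, where $m$ is the rotation number of the boundary particles and $r_n$ is exponentially small. This causes three difficulties.

* (i) We have no lower bound for combinations such as $2r_a-r_{a+1}-r_{a-1}$. The second Melnikov conditions may therefore fail for every value of the parameter.
* (ii) The frequency of a new mode is, up to a negligible error, a linear combination of $1$ and $m$. The non-degeneracy needed for the next step must come from the nonlinearity.
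* (iii) The relevant nonlinear coefficient is itself a series with small divisors, one of which is created by the mode opened at the preceding step.

### 1.1 Contour dynamics equation

We identify $\mathbb R^2$ with $\mathbb C$. Let $z(t,\cdot):\mathbb T\to\mathbb C$ be a smooth, positively oriented Jordan curve solving
$$
\partial_t z=F(z),\qquad F(z)(\theta):=-\frac1{4\pi}\int_{\mathbb T}\log|z(\theta)-z(\tilde\theta)|^2\,z_\theta(\tilde\theta)\,d\tilde\theta. \tag{1.2}
$$
Then the indicator function of its interior solves (1.1), see [MB, Chapter 8]. The area and the angular momentum $\int_D|z|^2dA$ are conserved.

The ellipse is parametrized by $Z_\gamma(\theta)=\gamma^{1/2}\cos\theta+i\gamma^{-1/2}\sin\theta$. As in [BHM], nearby patches are described by a radial deformation: $D_\gamma[\xi]$ is the domain bounded by $(1+2\xi(\theta))^{1/2}Z_\gamma(\theta)$. Put
$$
\kappa=\frac{\gamma-1}{\gamma+1},\qquad c_n^\pm=n\Omega_\gamma-\frac12\pm\frac{\kappa^n}2 .
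$$
A mode $n\ge3$ is *elliptic* if $c_n^->0$. Its frequency is then $\Omega_n(\gamma)=(c_n^+c_n^-)^{1/2}$, and we set $M_n=(c_n^+/c_n^-)^{1/4}$. Since $c_n^-$ decreases in $\gamma$, a mode that is elliptic at $\gamma_2$ is elliptic on $(1,\gamma_2]$.

### 1.2 Main result: bifurcation of almost periodic vortex patches

For $f=\sum f_\ell e^{i\ell\cdot x}$ on a torus, let $\|f\|_\rho=\sum|f_\ell|e^{\rho|\ell|}$, where $|\ell|$ is the $\ell^1$ norm. Let $\mathcal A_\rho$ be the corresponding Banach algebra. Infinite tori carry the product topology.

**Theorem 1.2.** *Let $1<\gamma_1<\gamma_2$, let $\mathbb S$ be a finite non-empty set of modes $n\geq3$ that are elliptic at $\gamma_2$, and fix $\alpha_n>0$ for $n\in\mathbb S$. Define*
$$
q_\gamma(\varphi,\theta)=\sum_{n\in\mathbb S}\alpha_n\big(M_n\cos\varphi_n\cos n\theta+M_n^{-1}\sin\varphi_n\sin n\theta\big).
$$
*There are $\rho>0$ and, for all small $\varepsilon>0$, measurable sets $\mathcal G_\varepsilon\subset[\gamma_1,\gamma_2]$ with $\lim_{\varepsilon\to0}|\mathcal G_\varepsilon|=\gamma_2-\gamma_1$, such that the following holds for every $\gamma\in\mathcal G_\varepsilon$.*

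1. ***(Analytic quasi-periodic patches)*** *There are $\Omega\in\mathbb R$, a Diophantine vector $\omega\in\mathbb R^{\mathbb S}$ and a real even function $\xi\in\mathcal A_\rho(\mathbb T^{\mathbb S}\times\mathbb T)$ with*
$$
\|\xi-\varepsilon q_\gamma\|_\rho+|\Omega-\Omega_\gamma|+\max_{n\in\mathbb S}|\omega_n-\Omega_n(\gamma)|\le\varepsilon^{3/2}, \tag{1.3}
$$
*such that $e^{i\Omega t}D_\gamma[\xi(\omega t,\cdot)]$ is a vortex patch solution of (1.1).*

2. ***(Almost periodic patches)*** *For every $\delta>0$ there are $\Omega^\infty\in\mathbb R$, a rationally independent sequence $\omega^\infty\in\mathbb R^{\mathbb S}\times\mathbb R^{\mathbb N}$ and a continuous injective map $\xi^\infty:\mathbb T^{\mathbb S}\times\mathbb T^{\mathbb N}\to\mathcal A_\rho(\mathbb T)$ such that*
$$
e^{i\Omega^\infty t}D_\gamma[\xi^\infty(\varphi+\omega^\infty t)]
$$
*is a vortex patch solution of (1.1) for every $\varphi$, and*
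$$
\sup_\varphi\|\xi^\infty(\varphi)-\xi(\varphi_{\mathbb S},\cdot)\|_\rho+|\Omega^\infty-\Omega|+\max_{n\in\mathbb S}|\omega^\infty_n-\omega_n|\le\delta .
$$
*These solutions are not quasi-periodic in any uniformly rotating frame.*

*All these patches have exactly the area and the angular momentum of $D_\gamma$.*

Some comments are in order.

1. **Comparison with [BHM].** Item 1 is their existence result with analytic in place of $H^{\bar s}$ regularity. As in their proof, the amplitudes are $\varepsilon$ times fixed positive numbers. Item 2 is the main novelty. We do not use their KAM theorem.
2. **Hyperbolic modes.** No stability of the ellipse is required, so $\gamma>3$ is allowed.
3. **Scope.** The additional modes are chosen in the proof and are very sparse, and their amplitudes decay very fast. We claim neither tori of full dimension nor stability.

*Related literature.* After [BHM], quasi-periodic Euler patches were found in a disc [HR] and near annuli [HHR]. Non-rigid periodic patches were found near leapfrogging point vortices [HHM] and near translating dipoles [FHM]. See the survey [Ga]. All these solutions have finitely many frequencies. Almost periodic Euler flows on flat tori were constructed by Franzoi and Montalto [FM], following [CF, EPT], by a construction without small divisors. They are not patches.

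Building infinite-dimensional tori by adding modes one by one is a scheme of Pöschel [Po], who used external parameters. It was carried out without external parameters for NLS by Bernier, Grébert and Robert [BGR], and very recently for perturbed mKdV and Benjamin–Ono equations by Wu and Yuan [WY] and by Huang [Hu]. These equations have superlinear dispersion and conserve momentum, and neither feature is available at the ellipse. Like [Hu], we open a very high mode and subtract the transport term from its frequency before computing the twist.

### 1.3 Ideas of proof and plan of the paper

**Lagrangian variables.** We parametrize the boundary so that its particles move linearly on a torus. The transport term then has constant coefficients from the start. The linearized operator is triangular, and its non-trivial diagonal entry is a Fourier multiplier plus an operator with analytic kernel (Section 2). This is in the spirit of the parametrization method [LGJV]. Taking the angular velocity as an unknown removes the degeneracy of the mode $2$, for which [BHM] used a symplectic reduction.

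**A KAM theorem with resonances.** Only finitely many second order resonances occur at each step. We collect them in a matrix block, which is never diagonalized (Sections 3 and 4). This deals with (i). Determinant conditions and the regrouping of resonant normal frequencies come from finite-dimensional KAM theory [Yo, XY], see also [Bo]. The measure estimates follow Rüssmann [Ru]. Section 5 applies the KAM theorem at the ellipse.

**The twist.** In Section 6 we show that a wave of large wave number $a$ and amplitude $\varepsilon$ oscillates, in the frame of the particles, with frequency approximately $\frac12-\frac12a^2\varepsilon^2\mathfrak T$. Here $\mathfrak T$ is the explicit series (5.1). For flat fronts, cubic coefficients of this kind were computed in [BH, HMSZ]. The condition $\mathfrak T\neq0$ resolves (ii). For (iii), the possibly singular term added to $\mathfrak T$ by the new wave turns out to have the sign of $\mathfrak T$, so the condition reproduces itself. Section 7 passes to the limit.

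**Notation.** We write $x=(\varphi,\theta)\in\mathbb T^d\times\mathbb T$, $e_n=e^{in\theta}$ and $f^*(x)=f(-x)$. The mean over all angles is $\langle f\rangle$, and $\mathcal H_\rho=\bigcap_{\rho'<\rho}\mathcal A_{\rho'}$. A function is *reversible* if its Fourier coefficients are real.

For a $\varphi$-dependent operator acting on functions of $\theta$, with matrix entries $\sum_kR_{nn'}(k)e^{ik\cdot\varphi}$, we set
$$
\|R\|_\rho=\sum|R_{nn'}(k)|\,e^{\rho(|k|+|n|+|n'|)}.
$$
Such operators are called *analytic kernels*, and we use the symbols $\mathcal A_\rho,\mathcal H_\rho$ for them too. They form an algebra acting boundedly on $\mathcal A_\rho$. Finally, $\mathrm{Wr}$ is the Wronskian with respect to $\gamma$.

## 2. The Lagrangian equation and its linearization

We look for solutions $z(t,\theta)=e^{i\Omega t}Z(\omega t,\theta+mt)$ of (1.2) with $Z$ reversible, so that $\bar Z=Z^*$. To obtain a holomorphic problem, we allow complex Fourier coefficients and replace $\bar Z$ by $W:=Z^*$. Inside integrals, a tilde means evaluation at $(\varphi,\tilde\theta)$.

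We call $Z\in\mathcal H_\rho$ a *contour* if
$$
\mathsf d_Z:=\frac{Z-\tilde Z}{e^{i\theta}-e^{i\tilde\theta}}
$$
has positive real part on the complex strip of width $\rho$. For real $\varphi$, a contour is a positively oriented Jordan curve. Define
$$
\mathsf Sf=-\frac1{4\pi}\int\Big[\log\Big(4\sin^2\frac{\theta-\tilde\theta}2\Big)+\log\mathsf d_Z+\log\mathsf d_Z^*\Big]\tilde f\,d\tilde\theta,\qquad F(Z)=\mathsf SZ_\theta .
$$
The bracket is $\log[(Z-\tilde Z)(W-\tilde W)]$. Its first term gives the multiplier $1/(2|n|)$ on $e_n$ for $n\ne0$, and $0$ on constants. The other two give an analytic kernel.

Since $\|\mathsf d_h\|_{\rho'}\le C\|h_\theta\|_{\rho'}$, this kernel and $F$ are holomorphic and bounded near a given contour for the norm $\|h\|_{\rho'}+\|h_\theta\|_{\rho'}$. The bounds are uniform for $\rho'$ in a compact subset of $[0,\rho)$.

With $U=(Z,\omega,m,\Omega)$ and $\mathfrak D=\omega\cdot\partial_\varphi+m\partial_\theta$, we have to solve
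$$
\mathcal F(U,\gamma):=\big(\mathcal E(U),\ \mathcal C(Z)-\mathcal C(Z_\gamma)\big)=0, \tag{2.1}
$$
$$
\mathcal E(U)=\mathfrak DZ+i\Omega Z-F(Z),\qquad \mathcal C(Z)=\Big(\frac{\langle WZ_\theta\rangle}{2i},\frac{\langle ZW^2Z_\theta\rangle}{4i}\Big).
$$
By Green's formula, $2\pi\mathcal C$ is the $\varphi$-average of the area and the angular momentum. We call $U$ reversible if $Z$ is reversible and the frequencies are real. In that case $\mathcal E/i$ is reversible and $\mathcal C$ is real.

Put $g^\sharp=-g^*$, so that $F^\sharp=\mathsf SW_\theta$. Introduce the Cauchy operator
$$
Q_Zf=-\frac1{2\pi i}\int\frac{\tilde f-f}{\tilde Z-Z}\,\tilde Z_\theta\,d\tilde\theta .
$$
It is the projection on negative Fourier modes plus an analytic kernel, because $\log(\tilde Z-Z)=\log(e^{i\tilde\theta}-e^{i\theta})+\log\mathsf d_Z$.

**Lemma 2.1 (Expansion of the velocity).** *Let $\partial_Z=Z_\theta^{-1}\partial_\theta$ and $T=\sum_{n\ge0}\frac{h^n}{n!}\partial_Z^n$. For small analytic $h$,*
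$$
F^\sharp(Z+h)=TF^\sharp(Z)-\tfrac i2\,TQ_ZT^{-1}G,\qquad G:=W+h^*-TW. \tag{2.2}
$$

*Proof.* Write $\tilde W_\theta=\partial_{\tilde\theta}(\tilde W-W)$ in $\mathsf SW_\theta$ and integrate by parts. This gives $F^\sharp(Z)=-\frac i2Q_ZW$.

Now $Z+h=Z(\varphi,\theta+\eta)$ for a small complex function $\eta$, and $T$ is composition with $\theta+\eta$. The integrand defining $Q_Z$ is holomorphic in $\tilde\theta$, so a shift of the path gives $Q_{Z+h}T=TQ_Z$. Apply this to $W+h^*=TW+G$. ∎

Let $\mu=1/(Z_\theta W_\theta)$, an even function. Splitting $h/Z_\theta$ and $g/Z_\theta$ into even and odd parts, we write uniquely
$$
h=Z_\theta(p-i\mu q),\qquad g=Z_\theta(g_p-i\mu g_q),
$$
with $q,g_p$ even and $p,g_q$ odd. Then $h^*=W_\theta(p+i\mu q)$ and $g^\sharp=W_\theta(g_p+i\mu g_q)$. Integration by parts gives $d\mathcal C[h]=(\langle q\rangle,\langle ZWq\rangle)$.

**Lemma 2.2 (Linearized operator).** *We have $d_Z\mathcal E[h]=g+h^*\mathcal E_\theta/W_\theta$, where*
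$$
g_q=\mathcal Lq,\qquad g_p=\mathfrak Dp+\mathcal Mq, \tag{2.3}
$$
$$
\mathcal L=\mathfrak D-\partial_\theta\mathsf S=\mathfrak D-\tfrac i2\operatorname{sgn}D+K_1,\qquad\mathcal M=b+K_2,
$$
$$
b=\mu\Big(2\Omega-\frac12+i\frac{\mathfrak DW_\theta}{W_\theta}-i\frac{\mathfrak DZ_\theta}{Z_\theta}\Big). \tag{2.4}
$$
*Here $D=-i\partial_\theta$, and $K_1,K_2$ are analytic kernels. The operator $\mathcal L$ exchanges even and odd functions. For reversible $U$, the operator $\mathcal L$ and the functions $\mu,b$ are real.*

*Proof.* The linear part of $G$ is $2iq/Z_\theta$. So (2.2) gives $dF^\sharp[h]=h\,\partial_ZF^\sharp+Q_Z(q/Z_\theta)$. Substitute $F^\sharp_\theta=\mathfrak DW_\theta-i\Omega W_\theta-\mathcal E^\sharp_\theta$. The last term produces $h^*\mathcal E_\theta/W_\theta$, and the others give
$$
g_p+i\mu g_q=\mathfrak D(p+i\mu q)+2i\mu q\Big(\frac{\mathfrak DW_\theta}{W_\theta}-i\Omega\Big)-\mu\Big(\frac q2+\frac i{2\pi}\,\mathrm{p.v.}\!\int\frac{Z_\theta\,\tilde q}{\tilde Z-Z}\,d\tilde\theta\Big).
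$$
The odd part of $\mathfrak DW_\theta/W_\theta$ is $-\mathfrak D\mu/(2\mu)$. The odd part of the integral is $2\pi\,\partial_\theta\mathsf Sq$. Its even part is $-\frac12\int\tilde q\,\partial_\theta\log\frac{Z-\tilde Z}{W-\tilde W}\,d\tilde\theta$, and this kernel is analytic. Separating even and odd parts proves (2.3). The last assertions follow from the formulas. ∎

We denote the full differential of $\mathcal F$ in $U$ by
$$
\mathcal B(h,\hat\omega,\hat m,\hat\Omega)=\big(d_Z\mathcal E[h]+\hat\omega\cdot\partial_\varphi Z+\hat mZ_\theta+i\hat\Omega Z,\ d\mathcal C[h]\big).
$$

## 3. Normal forms and small divisors

A *normal form* is an operator
$$
\mathcal N=\omega\cdot\partial_\varphi+m\partial_\theta-\tfrac i2\operatorname{sgn}D+A,
$$
where $A$ is a $\varphi$-independent analytic kernel which, for some $n_0$, preserves the space $E_0=\operatorname{span}\{e_n:|n|\le n_0\}$ and each line $\mathbb Ce_n$ with $|n|>n_0$.

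We label the blocks of $\mathcal N-\omega\cdot\partial_\varphi$ by $n\in\{0\}\cup\{|n|>n_0\}$. Thus $\Lambda_0$ is a matrix acting on $E_0$, and
$$
\Lambda_n=i\varpi_n,\qquad\varpi_n=nm-\tfrac12\operatorname{sgn}n+r_n,\qquad|r_n|\le\|A\|_\rho\,e^{-2\rho|n|}\qquad(|n|>n_0).
$$
The *divisors* of $\mathcal N$ are the following linear maps, with $k\in\mathbb Z^d$ and $j\in\mathbb Z$:

* (D0) $\ i(k\cdot\omega+jm+\iota/2)$, with $\iota\in\{0,\pm1,\pm2\}$ and $(k,j,\iota)\ne0$;
* (D1) $\ ik\cdot\omega+\Lambda_n$;
* (D2) $\ X\mapsto(ik\cdot\omega+\Lambda_n)X-X\Lambda_{n'}$, with $(k,n-n')\ne0$.

Their *heights* $L$ are $1+|k|+|j|$, $1+|k|+|n|$ and $1+|k|+|n|+|n'|$, respectively. A divisor *vanishes* if its determinant is zero.

Each divisor is a matrix of size at most $M=(2n_0+1)^2$ and has the form
$$
iv\cdot(\omega,m)+B,\qquad v=(k,j),\ (k,n)\ \text{ or }\ (k,n-n'). \tag{3.1}
$$
The matrices $B$ are uniformly bounded. So are their derivatives, if the data depend smoothly on $\gamma$. By Cramer's rule, the inverse of a divisor has norm at most $CL^M/|\det|$.

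**Definition 3.1.** A normal form is *admissible* if $(\omega,m)$ is rationally independent and, for some $\tau$, all but finitely many divisors satisfy $|\det|\ge L^{-\tau}$.

**Lemma 3.2 (Sublevel sets).** *Given $P\ge2$, $M\ge1$ and $C_0$, put $s=M(P-1)$. There are $c,C>0$ with the following property. Let $J$ be an interval of length at most $1$, and let $f:J\to\mathbb R^P$ satisfy $\|f\|_{C^{s+1}}\le C_0$ and $|\mathrm{Wr}(f)|\ge1/C_0$. Let $v\in\mathbb R^P$ with $|v|\ge\frac12$, and let $B$ be a matrix function of size at most $M$ with $\|B\|_{C^{s+1}}\le c|v|$. Then*
$$
\big|\{\gamma\in J:|\det(iv\cdot f+B)|\le t\}\big|\le Ct^{1/s},\qquad0<t\le1 .
$$

*Proof.* Let $M'$ be the size of $B$, and put $\hat v=v/|v|$. At each point, $\hat v\cdot f$ vanishes to order less than $P$. By compactness of the set of possible jets, some derivative of $(\hat v\cdot f)^{M'}$ of order at most $s$ has modulus at least a constant $c_1>0$.

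For small $c$, the same holds with $c_1/2$ for $g=\operatorname{Re}\big[(i|v|)^{-M'}\det(iv\cdot f+B)\big]$. As $g$ is bounded in $C^{s+1}$, we can split $J$ into boundedly many intervals, on each of which $|g^{(j)}|\ge c_1/4$ for one $j\le s$.

If $j=0$, the sublevel set is empty for small $t$. If $j\ge1$, we use the classical bound $|\{|g|\le t\}|\le C_j(t/c_1)^{1/j}$. ∎

**Lemma 3.3 (Generic admissibility).** *Let $d\ge1$. Suppose that $(\omega,m)$ is real, that $(\omega,m,A)$ depends smoothly on $\gamma$ in an interval, and that $\mathrm{Wr}(\omega,m)\ne0$. Then $\mathcal N$ is admissible for almost every $\gamma$.*

*Proof.* For $v\ne0$, the function $v\cdot(\omega,m)$ has isolated zeros. This gives rational independence almost everywhere.

Work on a short compact interval. Lemma 3.2 applies to all divisors (3.1) with $|v|$ above some constant. There are $O(L^{d+1})$ divisors of height $L$. So for large $\tau$, the Borel–Cantelli lemma shows that almost every $\gamma$ violates only finitely many of the bounds.

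It remains to consider bounded $v$ and large $L$. Such a divisor is of type (D2), with $n,n'$ large and of the same sign. It equals $iv\cdot(\omega,m)+i(r_n-r_{n'})$ with $v\ne0$, and so it stays away from zero as $L\to\infty$. ∎

**Lemma 3.4 (Regrouping).** *An admissible normal form is conjugate to an admissible one in which no divisor (D2) vanishes. The conjugating map and its inverse differ from $I$ by trigonometric polynomial kernels.*

*Proof.* Enlarge $E_0$ so that it contains all the modes occurring in vanishing divisors (D2). Choose one representative in each class of eigenvalues of $\Lambda_0$ modulo $i\omega\cdot\mathbb Z^d$. On the generalized eigenspace of $\lambda=\lambda_{\rm rep}+ik_\lambda\cdot\omega$, conjugate by $e^{-ik_\lambda\cdot\varphi}$. This replaces $\lambda$ by $\lambda_{\rm rep}$.

Determinants of type (D2) are products of factors $ik\cdot\omega+\lambda-\lambda'$. Inside $E_0$ with $k\neq0$, these are nonzero by the choice of representatives. The remaining ones are nonzero by the choice of $E_0$.

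With finitely many exceptions, each factor of a new determinant (D1) or (D2) is a factor of an old determinant of comparable height. All factors are $O(L)$, so each nonzero factor is bounded below by a negative power of $L$. Hence admissibility is preserved. ∎

## 4. A KAM theorem allowing second order resonances

**Definition 4.1.** A *reducible family* of width $\rho$ consists of a compact set $\Gamma\subset(1,\infty)$ and of $C^\infty$ maps $\gamma\mapsto U$, $\gamma\mapsto(\Phi^{\pm1}-I,A)$, defined near $\Gamma$ and taking values in the spaces of width $\rho$. We require that $U$ is reversible, that $A$ is block diagonal for a fixed $n_0$, and that for $\gamma\in\Gamma$:

* (R1) $Z$ is a contour and $\mathcal F(U,\gamma)=0$;
* (R2) $\Phi^{-1}\mathcal L\Phi$ is the normal form determined by $(\omega,m,A)$;
* (R3) $\mathcal B$ has a right inverse which is continuous on $C^\infty$ and preserves $\mathcal H_\rho$.

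We impose no symmetry on $\Phi$ or $A$.

Now split the angles as $\varphi=(\bar\varphi,\varphi')$, where $\varphi'$ consists of at least one "new" angle. Let $\omega'$ be the corresponding part of $\omega$, and put $\zeta=\gamma-\gamma_0$.

**Definition 4.2.** A *seed* at $\gamma_0$ is a formal power series $U(\zeta,\varepsilon)$, with reversible coefficients in $\mathcal H_\rho\times\mathbb R^{d+2}$, such that
$$
Z=Z_0(\zeta)+\varepsilon Y(\zeta)+O(\varepsilon^2),
$$
where $Z_0$ is independent of $\varphi'$ and $Z_0(0)$ is a contour. We call $\zeta=\varepsilon=0$ the *base point*, and we require:

* (S1) $\mathcal F(U,\gamma_0+\zeta)=0$ as a formal series;
* (S2) at the base point, $\mathcal L$ is conjugate to an admissible normal form by some $\Phi$ with $\Phi^{\pm1}-I\in\mathcal H_\rho$;
* (S3) the operator $\mathcal B_0$ is onto $\mathcal H_\rho\times\mathbb C^2$, where $\mathcal B_0$ is $\mathcal B$ at the base point with $\hat\omega'\cdot\partial_{\varphi'}Z$ replaced by $\hat\omega'\cdot\partial_{\varphi'}Y(0)$;
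* (S4) $\mathrm{Wr}(\omega,m)\ne0$ at the base point.

We write $U^{\le K}$ for the truncation at total degree $K$, and $I_\varepsilon=[\gamma_0-\varepsilon,\gamma_0+\varepsilon]$.

**Theorem 4.3 (KAM).** *Fix a seed, a width $\rho'<\rho$ and $K\in\mathbb N$. For all small $\varepsilon>0$ there is a reducible family $(\Gamma_\varepsilon,U_\varepsilon)$ of width $\rho'$, with $\Gamma_\varepsilon\subset I_\varepsilon$ and $|\Gamma_\varepsilon|/|I_\varepsilon|\to1$ as $\varepsilon\to0$, such that:*

*(a) $\|\partial_\gamma^j(U_\varepsilon-U^{\le2K}(\gamma-\gamma_0,\varepsilon))\|_{\rho'}\le\varepsilon^K$ on $I_\varepsilon$ for $j\le K$;*

*(b) for some $\upsilon,\tau>0$ independent of $\varepsilon$, every divisor (D0) that is nonzero at the base point has modulus at least $\upsilon L^{-\tau}$ on $\Gamma_\varepsilon$.*

*Proof.* **Step 1. Preparation.** By Lemma 3.4 we may assume that no divisor (D2) vanishes at the base point. The finitely many divisors (D0) and (D1) that vanish there are called *exceptional*. All the others satisfy $|\det|\ge4\upsilon L^{-\tau_0}$ at the base point, for some $\upsilon<1/4$ and $\tau_0>0$. Put
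$$
s=Md,\qquad c_0=(\tau_0+M+2)^{-1},\qquad\tau=\tau_0+s(d+2+2/c_0).
$$

Suppose that $\Phi^{-1}\mathcal L\Phi=\mathcal N+R$, and let $R^{\rm d}$ be the $\varphi$-average of the diagonal blocks of $R$. Replacing $(\Phi,A)$ by $(\Phi(I+\Psi),A+R^{\rm d})$ replaces $R$ by
$$
(I+\Psi)^{-1}\big([\mathcal N,\Psi]+R-R^{\rm d}+R\Psi-\Psi R^{\rm d}\big). \tag{4.1}
$$
The homological equation $[\mathcal N,\Psi]+R-R^{\rm d}=0$ is solved by inverting the divisors (D2).

If $U$ changes and the frequencies in $\mathcal N$ are changed accordingly, then $R$ changes by an analytic kernel. Indeed $[\partial_\varphi,\Phi]$ and $[\partial_\theta,\Phi]$ are analytic kernels. Solving the homological equation at the base point, degree by degree, we therefore obtain formal series $\Phi(\zeta,\varepsilon)$ and $A(\zeta,\varepsilon)$ with coefficients in $\mathcal H_\rho$ and with $R=0$.

Let $(U_0,\Phi_0,A_0)$ be the truncations of the three series at a large degree $K'\geq 2K$, to be fixed below.

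**Step 2. Iteration.** Choose widths $\rho>\rho_0>\rho_1>\dots>\rho_\infty>\rho'$, with $\rho_\nu-\rho_{\nu+1}$ proportional to $(\nu+1)^{-2}$. Put
$$
N_\nu=2^\nu/\varepsilon,\qquad\delta_\nu=\varepsilon^{K'(3/2)^\nu},\qquad h_0=\varepsilon,\qquad h_{\nu+1}=N_\nu^{-\tau-M-2}.
$$
At step $\nu$ we write $X\prec X'$ for $X\le N_\nu^CX'$, where $C$ is independent of $\nu,\varepsilon,K'$. The parameter $\varepsilon$ is taken small after $K'$ is fixed.

Each estimate below uses a fixed fraction of $\rho_\nu-\rho_{\nu+1}$. With this loss of width, a derivative costs a factor $\prec1$. Discarding the Fourier modes of height greater than $N_\nu$ produces a relative error at most $\delta_\nu$.

We construct compact sets $I_\varepsilon=\Gamma_0\supset\Gamma_1\supset\cdots$ and data $(U_\nu,\Phi_\nu,A_\nu)$ that are holomorphic on the complex $h_\nu$-neighborhood $O_\nu$ of $\Gamma_\nu$. The data will satisfy:

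* $U_\nu$ is reversible for real $\gamma$;
* $\|\mathcal F(U_\nu,\gamma)\|_{\rho_\nu}+\|R_\nu\|_{\rho_\nu}\le\delta_\nu$;
* for $\nu\ge1$, the increments from step $\nu-1$, together with two angular derivatives, are $\prec\delta_{\nu-1}$ in width $\rho_\nu$.

This holds for $\nu=0$ by Step 1.

Assume it holds up to $\nu$. Let $\Gamma_{\nu+1}$ be the set of $\gamma\in\Gamma_\nu$ at which all non-exceptional divisors of $\mathcal N_\nu$ with $L\le N_\nu$ satisfy
$$
|\det|\ge\upsilon L^{-\tau}. \tag{4.2}
$$
For large $K'$, the data are within $O(\varepsilon)$ of their base values. By Cauchy's estimate, their $\gamma$-derivatives are $O(1)$ on $O_{\nu+1}$. So the determinants have derivatives $O(L^M)$, and (4.2) holds on $O_{\nu+1}$ with $\upsilon/2$.

*An approximate right inverse.* Let $\mathcal B_\nu'$ be $\mathcal B(U_\nu)$ with $\hat\omega'$ replaced by $\hat\omega'/\varepsilon$. Let $\Pi$ project on the modes of height at most $N_\nu$. Let $\Pi_{\rm ex}$ project on the finitely many modes belonging to exceptional divisors (D1). Given $f=(g,c)\in\mathcal A_{\rho_\nu}\times\mathbb C^2$, define $h=h(f)$ by its components
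$$
q=\text{even part of }\ \Phi_\nu\mathcal N_\nu^{-1}\Pi(I-\Pi_{\rm ex})\Phi_\nu^{-1}g_q,
$$
$$
p=\mathfrak D^{-1}\Pi\big(g_p-\mathcal Mq-\langle g_p-\mathcal Mq\rangle\big).
$$
Then $\|h\|\prec\|f\|_{\rho_\nu}$. By Lemma 2.2 and the bounds on $\mathcal F(U_\nu,\gamma)$ and $R_\nu$,
$$
\mathcal B'_\nu(h,0)=f-\sum_iw_i(f)\,y_i+\text{error},\qquad\|\text{error}\|\prec\delta_\nu\|f\|_{\rho_\nu}. \tag{4.3}
$$
The sum has a fixed number of terms. The vectors $y_i$ are:

* $(Z_\theta,0)$;
* the two basis vectors of $\{0\}\times\mathbb C^2$;
* $(-i\mu Z_\theta\,o,0)$, where $o$ is the odd part of the image under $\Phi_\nu$ of a mode in the range of $\Pi_{\rm ex}$.

The corresponding functionals $w_i$ are $\langle g_p-\mathcal Mq\rangle$, the components of $c-d\mathcal C[h]$, and Fourier coefficients of $\Phi_\nu^{-1}g_q$. They involve only values on the real torus, and $\upsilon,\tau$ are fixed. Hence $|w_i(f)|\le C\|f\|_{\rho'}$, uniformly in $\nu$ and $\varepsilon$.

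By (S3), choose fixed vectors $x_i\in\mathcal H_\rho\times\mathbb C^{d+2}$ such that $\mathcal B_0x_i$ is the base value of $y_i$. Since $\varepsilon^{-1}\partial_{\varphi'}Z_\nu=\partial_{\varphi'}Y(0)+O(\varepsilon)$, we have $\|\mathcal B'_\nu x_i-y_i\|_{\rho_\nu}=O(\varepsilon)$. Thus
$$
V=\sum_iw_i(\cdot)\,(\mathcal B_\nu'x_i-y_i)
$$
has norm $O(\varepsilon)$ on $\mathcal A_{\rho_\nu}\times\mathbb C^2$. Set
$$
G_\nu f=(h(f'),0)+\sum_iw_i(f')x_i,\qquad f'=(I+V)^{-1}f. \tag{4.4}
$$
By (4.3), $\|G_\nu f\|\prec\|f\|_{\rho_\nu}$ and $\|\mathcal B'_\nu G_\nu f-f\|\prec\delta_\nu\|f\|_{\rho_\nu}$.

*Correction of $U$.* Let $X(\gamma)$ be $-G_\nu\mathcal F(U_\nu,\gamma)$ with its $\hat\omega'$ component divided by $\varepsilon$. Replace each Fourier coefficient and each frequency component $X_\ell(\gamma)$ by $\frac12\big(X_\ell(\gamma)+\overline{X_\ell(\bar\gamma)}\big)$. The result is holomorphic, and reversible for real $\gamma$. It still solves the linearized equation up to an error $\prec\delta_\nu^2$, because $U_\nu$ is reversible on the real axis.

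Put $U_{\nu+1}=U_\nu+X$. Then $\|X\|\prec\delta_\nu$, and Taylor's formula gives $\|\mathcal F(U_{\nu+1},\gamma)\|\prec\delta_\nu^2$.

*Correction of $\Phi$ and $A$.* After the change of $U$, the remainder $R$ is still $\prec\delta_\nu$. Solve the homological equation for $\mathcal N_\nu$, truncated at height $N_\nu$. Then $\|\Psi\|\prec\delta_\nu$. The change of frequencies contributes a term $\prec\delta_\nu^2$ to $[\mathcal N,\Psi]$. So (4.1) gives $\|R_{\nu+1}\|\prec\delta_\nu^2$.

For large $K'$ we have $N_\nu^C\delta_\nu^2\le\delta_{\nu+1}$ for all $\nu$, which closes the induction.

**Step 3. The limit.** Let $\chi_\nu$ be a real cut-off function, equal to $1$ near $\Gamma_{\nu+1}$ and supported in $O_{\nu+1}\cap\mathbb R$, with $|\partial^j\chi_\nu|\le C_jh_{\nu+1}^{-j}$. Put
$$
U_\varepsilon=U_0+\sum_\nu\chi_\nu(U_{\nu+1}-U_\nu),
$$
and define $\Phi$ and $A$ in the same way. The $j$-th derivative of the $\nu$-th term is at most $C_jN_\nu^{C(j+1)}\delta_\nu$. So the limits are $C^\infty$.

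Fix $K'$ so large that (a) holds and that $(\omega,m,A)$ is within $O(\varepsilon)$, in $C^{s+1}(I_\varepsilon)$, of its truncated series.

On $\Gamma_\varepsilon=\bigcap_\nu\Gamma_\nu$, properties (R1) and (R2) hold. So does (4.2) for all non-exceptional divisors of the limit, which gives (b). Formula (4.4) without truncation now defines an exact right inverse. It is continuous on $C^\infty$ and preserves $\mathcal H_{\rho'}$, because the inverse divisors grow polynomially and $V$ has finite rank. This is (R3).

**Step 4. Measure estimate.** For $\gamma\in\Gamma_\nu$, the limit data differ from those of step $\nu$ by $\prec\delta_\nu$. By induction on $\nu$, the set $\Gamma_\varepsilon$ therefore contains every $\gamma\in I_\varepsilon$ at which all non-exceptional divisors of the limit satisfy $|\det|\ge2\upsilon L^{-\tau}$. We distinguish three cases.

* If $L\le\varepsilon^{-c_0}$, the bound holds on all of $I_\varepsilon$, since the determinant is within $C\varepsilon L^M$ of its base value.
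* If $L>\varepsilon^{-c_0}$ and $|v|$ in (3.1) is below a fixed constant, it also holds on all of $I_\varepsilon$. The reason is the one given at the end of the proof of Lemma 3.3.
* For the remaining divisors, Lemma 3.2 applies uniformly in $\varepsilon$, by (S4).

Hence the excluded measure is at most
$$
C\sum_{L>\varepsilon^{-c_0}}L^{d+1-\tau/s}\le C\varepsilon^2=o(|I_\varepsilon|).\qquad∎
$$

Seeds arise from linear oscillations about a reducible family. In the next lemma $\omega$ denotes the old frequencies only, and $k'$ is the Fourier index of $\varphi'$. We write $\mathsf e_i$ for the canonical basis vectors.

**Lemma 4.4 (Construction of seeds).** *Let $(\Gamma,U)$ be a reducible family, and let $\gamma_0$ be an accumulation point of $\Gamma$. Suppose that finitely many real functions $\omega_i'(\gamma)$ and nonzero reversible functions $q_i(\gamma)\in\mathcal A_\rho$, smooth in $\gamma$, satisfy $\mathcal Lq_i=i\omega_i'q_i$ on $\Gamma$. Assume that at $\gamma_0$:*

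*(i) $\mathcal N+\omega'\cdot\partial_{\varphi'}$ is admissible, and $\mathrm{Wr}(\omega,\omega',m)\ne0$;*

*(ii) for each $k'\ne0$, none of the numbers $i(k\cdot\omega+k'\cdot\omega')+\lambda$ vanishes, except for at most one when $k'=\pm\mathsf e_i$. Here $k$ is arbitrary, and $\lambda$ runs over the eigenvalues of the blocks of $\mathcal N$, counted with multiplicity.*

*Then there is a seed whose $\varepsilon^0$ term is the Taylor series of $(U,\omega')$ at $\gamma_0$. Its frequencies have no $\varepsilon^1$ term, and the $q$-component of $Y$ is*
$$
q_Y=\sum_i\big(q_ie^{-i\varphi_i'}+q_i^*e^{i\varphi_i'}\big).
$$

*Proof.* A smooth function that vanishes on $\Gamma$ is flat at $\gamma_0$. So all identities valid on $\Gamma$ hold for the Taylor series, and (S1) holds at order $\varepsilon^0$. By (2.3), it holds at order $\varepsilon$ if we take $p_Y=-\mathfrak D^{-1}\mathcal Mq_Y$, where $\mathfrak D$ now includes $\omega'\cdot\partial_{\varphi'}$. This inverse exists as a formal series in $\zeta$ by (i). Also (S2) and (S4) follow from (i).

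To prove (S3), decompose into harmonics in $\varphi'$. The harmonic $k'=0$ is solved by (R3). For the others we first solve the $q$-equation in (2.3). By parity, it suffices to treat those $k'$ whose first nonzero entry is negative.

If $k'\ne-\mathsf e_i$, the operator $\mathcal L+ik'\cdot\omega'$ is invertible by (ii). If $k'=-\mathsf e_i$, it has a simple zero eigenvalue with eigenfunction $q_i$. The term $-i\hat\omega'_iq_i$ then supplies the direction missing from its range.

The $p$-equation is solved by inverting $\mathfrak D$. By admissibility, the inverses grow polynomially in the height, so the solution lies in $\mathcal H_\rho$.

At order $\varepsilon^j$ with $j\ge2$, the unknowns are the $\varepsilon^j$ coefficients of $(Z,\omega,m,\Omega)$ and the $\varepsilon^{j-1}$ coefficient of $\omega'$. They enter through a formal series of operators in $\zeta$ with constant term $\mathcal B_0$. So we can solve degree by degree, taking real parts of the Fourier coefficients to keep reversibility.

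For $j=2$ the known term has no harmonic $\pm\mathsf e_i$. We may therefore take the $\varepsilon^1$ coefficient of $\omega'$ to be zero, and let the $\varepsilon^2$ coefficient of $Z$ contain only the harmonics of the known term. On the harmonic $0$ we always use the right inverse given by (R3). ∎

## 5. Bifurcation from the Kirchhoff ellipses

For $\ell=(k,j)$ put $\Delta_\ell=k\cdot\omega+jm$. The *twist* of a reversible solution $U$ is
$$
\mathfrak T(U)=\langle\mu^2\rangle+\sum_{\ell\in\mathbb Z^{d+1}}\frac{|b_\ell|^2}{\frac14-\Delta_\ell^2}, \tag{5.1}
$$
where $b_\ell$ are the Fourier coefficients of the function (2.4).

Let $D(\varphi)$ be the interior of $Z(\varphi,\cdot)$. Let $\mathsf f_i(Z)\in L^1(\mathbb T^{i-1}\times\mathbb R^2)$ be the average of $e^{-i\varphi_i}\mathbf 1_{D(\varphi)}$ over the angles $\varphi_j$ with $j\ge i$. It depends continuously on $Z$.

**Definition 5.1.** A reducible family with $d\ge1$ is *regular* if, at every $\gamma\in\Gamma$:

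* (R4) $\mathrm{Wr}(1,\omega,m)\ne0$;
* (R5) all divisors (D0) have modulus at least $\upsilon L^{-\tau}$, for some $\upsilon,\tau>0$, and $\mathfrak T\ne0$;
* (R6) $\mathsf f_i\ne0$ for $1\le i\le d$.

**Remark 5.2.** If $K\ge2$ and the seed comes from Lemma 4.4, the family in Theorem 4.3 satisfies (R6) for the new angles when $\varepsilon$ is small. Indeed, for a smooth test function $\chi$, the $e^{i\varphi_i'}$ coefficient of $\int_{D(\varphi)}\chi\,dA$ is
$$
\varepsilon\int\chi(Z_0)\,q_i^*\,d\theta+O(\varepsilon^2).
$$
The integral is nonzero for suitable $\chi$ and $\bar\varphi$. For the old angles, (R6) persists by continuity.

Fix $\rho_*>0$ with $\kappa e^{2\rho_*}<1$ at $\gamma_2$.

**Lemma 5.3 (The ellipse).** *The map $\gamma\mapsto(Z_\gamma,m=\Omega_\gamma,\Omega=\Omega_\gamma)$ is a reducible family with $d=0$ and width $\rho_*$, near every $\gamma_0\in[\gamma_1,\gamma_2]$ at which no $c_n^-$, $n\ge1$, vanishes. Its twist is nonzero for almost every $\gamma$.*

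*Proof.* We have $Z_\gamma=(1-\kappa^2)^{-1/2}(e_1+\kappa e_{-1})$ and $\Omega_\gamma=(1-\kappa^2)/4$. Also $\mathsf d_Z$ is a positive multiple of $1-\kappa e^{-i(\theta+\tilde\theta)}$. Expanding its logarithm gives
$$
\mathsf Se_n=\frac{e_n+\kappa^{|n|}e_{-n}}{2|n|}\quad(n\ne0),\qquad\mathsf S1=\text{const}.
$$
Property (R1) follows by substitution. In agreement with [BHM], we also get
$$
\mathcal L1=0,\qquad\mathcal L\cos n\theta=-c_n^-\sin n\theta,\qquad\mathcal L\sin n\theta=c_n^+\cos n\theta. \tag{5.2}
$$
For large $n$, the block on $\operatorname{span}(e_n,e_{-n})$ is diagonalized by a matrix $I+O(\kappa^n)$. This gives (R2).

For (R3), note that $ZW$ is a constant plus a nonzero multiple of $\cos2\theta$. So the two constraints determine the coefficients of $1$ and $\cos2\theta$ in $q$. The $q$-component of $iZ$ is $-\frac12(ZW)_\theta$, a nonzero multiple of $\sin2\theta$. Thus $\hat\Omega$ solves the $\sin2\theta$ part of the $q$-equation. The other coefficients of $q$ are found by dividing by $c_n^-$. Finally, $\hat m$ and $p$ solve the mean and the mean-free part of the $p$-equation.

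We now compute the twist. We have $\mu=\sum_{j\in\mathbb Z}\kappa^{|j|}e_{2j}$ and $b=\mu(2m+2m\mu-\frac12)$. The coefficient of $e_{2j}$ in $\mu^2$ is $\kappa^{|j|}\big(|j|+\frac{1+\kappa^2}{1-\kappa^2}\big)$, so $b_{2j}=\kappa^{|j|}(\frac12+2m|j|)$. With $y=\kappa^2=1-4m$, this gives
$$
\mathfrak T=\frac{1+y}{1-y}+\sum_{j\in\mathbb Z}y^{|j|}\,\frac{1+|j|(1-y)}{1-|j|(1-y)} .
$$
This function is meromorphic in $|y|<1$ and has a pole at $y=\frac12$. So it is not identically zero. ∎

**Proposition 5.4 (The first tori).** *For almost every $\gamma_0\in[\gamma_1,\gamma_2]$ and all small $\varepsilon$, there is a regular family $(\Gamma_\varepsilon,U_\varepsilon)$ with $|\mathbb S|$ frequencies and width $3\rho_*/4$, such that $\Gamma_\varepsilon\subset I_\varepsilon$ and $|\Gamma_\varepsilon|/|I_\varepsilon|\to1$. On $\Gamma_\varepsilon$,*
$$
Z_\varepsilon=Z_\gamma+\varepsilon Y+O(\varepsilon^2),\qquad\omega_n=\Omega_n(\gamma)+O(\varepsilon^2),\qquad\Omega=\Omega_\gamma+O(\varepsilon^2),
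$$
*where $Y=O(1)$ has $q$-component $q_\gamma$. The constants depend on $\gamma_0$.*

*Proof.* By (5.2), the eigenvalues of $\mathcal L$ on the mode $n$ are:

* $0$ for $n=0$ and $n=2$, since $c_2^+=0$;
* $\pm i\Omega_\gamma$ for $n=1$;
* $\pm i(c_n^+c_n^-)^{1/2}$ for $n\ge3$.

For $n\ge3$ we have $c_n^+>0$, because $1-y^{n/2}<\frac n2(1-y)$. So the non-elliptic modes $n\ge3$ have real nonzero eigenvalues, outside a finite set of $\gamma$.

As in [BHM, Section 5], an elliptic frequency continues analytically to $y=0$, where
$$
\Omega_n=n\Omega_\gamma-\frac12-\frac{y^n}{2(n-2)}+O(y^{n+1}).
$$
Hence $1$, $\Omega_\gamma$ and any finite set of the elliptic $\Omega_n$ are linearly independent analytic functions.

Take $\omega'=(\Omega_n)_{n\in\mathbb S}$ and $q_n=\frac{\alpha_n}2(M_n\cos n\theta+iM_n^{-1}\sin n\theta)$. By (5.2), $\mathcal Lq_n=i\Omega_nq_n$. Linear independence and Lemma 3.3 show that, for almost every $\gamma_0$, conditions (i) and (ii) of Lemma 4.4 hold, $\mathrm{Wr}(1,\omega',m)\ne0$, and no divisor (D0) vanishes.

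Apply Lemma 4.4 and Theorem 4.3 with $K=|\mathbb S|+2$. Part (a) gives the expansions and (R4). Part (b) gives the Diophantine bounds in (R5). By (a), (b) and dominated convergence, $\mathfrak T(U_\varepsilon)$ tends to the twist of the ellipse at $\gamma_0$, uniformly on $\Gamma_\varepsilon$. That twist is nonzero for almost every $\gamma_0$. Remark 5.2 gives (R6). ∎

## 6. Opening a high mode

Throughout this section $(\Gamma,U)$ is a regular family of width $\rho$, with $d$ frequencies $\omega$. We add one angle $\varphi'$, with frequency
$$
\omega'=\operatorname{Re}\varpi_a=am-\tfrac12+\operatorname{Re}r_a,
$$
where the integer $a$ is large. Every $\gamma$-derivative of $r_a$ is $O(e^{-2\rho a})$.

### 6.1 Non-resonance conditions

For large $a$, the number $\varpi_a$ is real on $\Gamma$. To see this, note that $\mathcal L$ is real and reverses parity. So $(\overline{\Phi e_a})^*$ is an eigenfunction of $\mathcal L$ with eigenvalue $i\overline{\varpi_a}$. Its image under $\Phi^{-1}$ is $e_a+O(e^{-\rho a})$, which has a nonzero coefficient on $e_a$. Hence $\overline{\varpi_a}=\varpi_a$.

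Consequently
$$
q_a=\tfrac12\big(\Phi e_a+(\overline{\Phi e_a})^*\big)=e_a+O(e^{-\rho a})
$$
is a reversible eigenfunction. From now on $r_a$ stands for its real part.

Among the divisors with $k'\ne0$, we call *trivial*:

* those of type (D1) with $(k,k',n)=(0,\mp1,\pm a)$;
* those of type (D0) with $k=0$, $j=-k'a$ and $\iota=k'$. These equal $ik'r_a$.

**Lemma 6.1.** *For almost every $\gamma_0\in\Gamma$ there are $a_0,\upsilon,\tau$ such that the following holds at $\gamma_0$ for all $a\ge a_0$.*

*(i) All non-trivial divisors (D0) and (D1) with $k'\ne0$ satisfy $|\det|\ge\upsilon(a+L)^{-\tau}$.*

*(ii) The hypotheses of Lemma 4.4 hold for $(\omega',q_a)$.*

*(iii) Either $r_a(\gamma_0)\ne0$, or $r_a$ is flat at $\gamma_0$.*

*Proof.* Work on a short interval on which $\mathrm{Wr}(1,\omega,m)$ is bounded away from zero. The divisors in (i) have the form $iv\cdot(1,\omega,m)+B$, as follows.

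| divisor | $v$ | $B$ |
|---|---|---|
| (D0) | $(\frac{\iota-k'}2,\ k,\ k'a+j)$ | $ik'r_a$ |
| (D1), $n\neq0$ | $(-\frac{k'+\operatorname{sgn}n}2,\ k,\ k'a+n)$ | $i(k'r_a+r_n)$ |
| (D1), $n=0$ | $(-\frac{k'}2,\ k,\ k'a)$ | $ik'r_a+\Lambda_0$ |

The vector $v$ is zero exactly for the trivial divisors. Otherwise $|v|\ge\frac12$ and $|k'|\le6|v|$.

For type (D1), either $|n|\ge a/2$, so that $r_n$ is exponentially small in $a$, or $|v|\ge a/2$. In every case $\|B\|_{C^{s+1}}/|v|$ tends to zero uniformly as $a\to\infty$. So Lemma 3.2 applies for $a\ge a_0$.

For large $\tau$, the total measure excluded by (i), summed over all $a\ge a_0$ and all divisors, is at most $C\upsilon^{1/s}$. Letting $\upsilon\to0$ proves (i) almost everywhere.

Next, $\mathrm{Wr}(\omega,\omega',m)=\mathrm{Wr}(\omega,-\frac12+r_a,m)$ is nonzero for large $a$, by (R4). Together with Lemma 3.3 and (i), this gives (ii).

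Finally, a smooth function is flat at its non-isolated zeros, and its isolated zeros form a countable set. This gives (iii). ∎

### 6.2 The nonlinear frequency shift

Fix $\gamma_0$ as in Lemma 6.1, and consider the seed given by Lemma 4.4. At $\zeta=0$ write
$$
Z+\varepsilon Z_1+\varepsilon^2Z_2+\cdots,\qquad\omega+\varepsilon^2\omega_2+\cdots,\qquad m+\varepsilon^2m_2+\cdots,
$$
where $Z=Z(\gamma_0)$. The phase $\psi=a\theta-\varphi'$ of the new wave advances, along particle trajectories, at the rate
$$
\sigma:=am-\omega'=\tfrac12-r_a+\varepsilon^2\sigma_2+\cdots .
$$

**Proposition 6.2 (Twist formula).** *As $a\to\infty$,*
$$
\sigma_2=-\tfrac12a^2\,\mathfrak T(U(\gamma_0))+O(a),\qquad|\omega_2|+|m_2|=O(a).
$$

*Proof.* **Step 1. Symbols.** Consider families, indexed by $a$, of the form $f=\sum_{|l|\le3}f_l(\varphi,\theta)e^{il\psi}$. We write $f\in\Sigma^j$ if every $C^r$ norm of every $f_l$ is $O(a^j)$, and we put $\Sigma^{-\infty}=\bigcap_j\Sigma^j$. The derivative $\partial_\theta$ raises the order by one, except on the harmonic $l=0$, where it preserves the order.

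Let $\mathfrak D_0$ be the old operator $\omega\cdot\partial_\varphi+m\partial_\theta$, and let $Q=Q_Z$. On a harmonic $l\ne0$, the amplitudes $f_l$ have rapidly decreasing Fourier coefficients, so analytic kernels map into $\Sigma^{-\infty}$. Modulo $\Sigma^{-\infty}$, our operators therefore act on these amplitudes as follows:
$$
Q\simeq\chi(l):=\mathbf 1_{l<0},\qquad\mathcal M\simeq b,\qquad\mathfrak D\simeq\mathfrak D_0+\tfrac{il}2,\qquad\mathcal L\simeq\mathfrak D_0+\tfrac i2(l-\operatorname{sgn}l).
$$
On the harmonic $l=0$, the operator $Q$ preserves each $\Sigma^j$.

By (R5), the operators $\mathfrak D_0\pm\frac i2$ and $\mathfrak D_0\pm i$ are invertible on $C^\infty$, and they do not depend on $a$. Consider the exact inverses of $\mathfrak D$ on $l=\pm1,\pm2$ and of $\mathcal L$ on $l=\pm2$. By Lemma 6.1(i), they lose a fixed number of derivatives and a fixed power of $a$, so they preserve $\Sigma^{-\infty}$. They consequently agree with the model inverses modulo $\Sigma^{-\infty}$, and they preserve every $\Sigma^j$.

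**Step 2. First order.** Modulo $\Sigma^{-\infty}$, the components of $Z_1$ are
$$
q_1=e^{i\psi}+e^{-i\psi},\qquad p_1=\beta e^{i\psi}+\bar\beta e^{-i\psi},\qquad\beta=-(\mathfrak D_0+\tfrac i2)^{-1}b .
$$
Thus $Z_1\in\Sigma^0$, and
$$
\eta:=Z_1/Z_\theta\simeq ue^{i\psi}+ve^{-i\psi},\qquad u=\beta-i\mu,\quad\bar v=\beta+i\mu .
$$
We use (2.2) with $G=\varepsilon G_1+\varepsilon^2G_2+\cdots$, where $G_1=2i\mu W_\theta q_1$. Writing $\partial=\partial_Z$, we have
$$
TQT^{-1}=Q+[h\partial,Q]+\mathcal Q(h)+O(h^3),
$$
$$
\mathcal Q(h)=\tfrac12h^2\partial^2Q-h\partial Qh\partial+Qh\partial h\partial-\tfrac12Qh^2\partial^2 .
$$

**Step 3. Second order.** The part of (2.2) quadratic in $Z_1$ is $-\frac i2[Z_1\partial,Q]G_1$ plus an element of $\Sigma^0$. The commutator belongs to $\Sigma^1$.

Its harmonics $\pm2$ belong to $\Sigma^{-\infty}$. Indeed, they come from harmonics of $Z_1$ and $G_1$ of the same sign, and then both occurrences of $Q$ act as the same constant.

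The quadratic part of the constraints is $O(a)$. By Step 1 and (R3), we conclude that:

* the harmonics $\pm2$ of $Z_2$ and $G_2$ belong to $\Sigma^0$;
* their harmonics $0$ belong to $\Sigma^1$;
* the $\varepsilon^2$ coefficients of $\omega,m,\Omega$ are $O(a)$.

**Step 4. Third order.** Apart from the term linear in $Z_3$, the $\varepsilon^3$ coefficient of (2.2) is, modulo $\Sigma^1$,
$$
-\tfrac i2\big([Z_2\partial,Q]G_1+[Z_1\partial,Q]G_2+\mathcal Q(Z_1)G_1\big).
$$
Both commutators lie in $\Sigma^1$. For the harmonics $\pm2$ of $Z_2$ and $G_2$, this follows by counting orders. The harmonic $0$ of $Z_2$ does not change the harmonics of $G_1$, so its contribution is in $\Sigma^{-\infty}$. On the harmonic $0$ of $G_2$, the derivative costs no power of $a$.

In $\mathcal Q(Z_1)G_1$, modulo $\Sigma^1$, both derivatives fall on the phases. Let $l_1,l_2$ be the harmonics of the outer and inner factors $\eta$, let $l$ be that of $G_1$, and put $l_0=l_1+l_2+l$. The multiplier is
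$$
-a^2\Big[\tfrac12l^2\big(\chi(l)-\chi(l_0)\big)+l(l+l_2)\big(\chi(l_0)-\chi(l+l_2)\big)\Big].
$$
Of the six triples with $l_0=\pm1$, only two contribute. The triple $(l_1,l_2,l)=(1,1,-1)$ gives $-a^2/2$, and $(-1,-1,1)$ gives $a^2/2$. Thus the contribution to the harmonics $\pm1$ of $\mathcal E^\sharp=W_\theta(g_p+i\mu g_q)$ is
$$
\tfrac12a^2\mu W_\theta\big(u^2e^{i\psi}-v^2e^{-i\psi}\big).
$$
The functions $g_p,g_q$ are real. So the coefficient of $e^{i\psi}$ in $g_q$ is
$$
\frac{a^2}{4i}(u^2+\bar v^2)=-\frac i2a^2(\beta^2-\mu^2).
$$

The second order frequency corrections contribute $\sigma_2\partial_\psi Z_1$ modulo $\Sigma^1$. The third order ones affect only the harmonic $0$. Hence the harmonic $l=1$ of the $q$-equation reads
$$
\mathcal Lq_3+i\Big(\sigma_2-\tfrac12a^2(\beta^2-\mu^2)\Big)e^{i\psi}+\sigma_2\,\Sigma^{-\infty}\subset\Sigma^1. \tag{6.1}
$$
Here the term $\sigma_2\,\Sigma^{-\infty}$ stands for the error coming from $q_1-e^{i\psi}-e^{-i\psi}$.

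Apply the functional $f\mapsto\langle e^{-i\psi}\Phi^{-1}f\rangle$. It annihilates $\mathcal Lq_3$ exactly, and on symbols it equals $\langle e^{-i\psi}f\rangle$ up to $O(a^{-\infty})$. This gives
$$
\sigma_2=\tfrac12a^2\langle\beta^2-\mu^2\rangle+O(a).
$$
Finally, since $b$ is real,
$$
\langle\beta^2\rangle=\sum_\ell\frac{b_\ell b_{-\ell}}{i(\frac12+\Delta_\ell)\,i(\frac12-\Delta_\ell)}=-\sum_\ell\frac{|b_\ell|^2}{\frac14-\Delta_\ell^2},
$$
and the claim follows from (5.1). ∎

### 6.3 The inductive step

**Proposition 6.3 (Adding a frequency).** *Let $\rho'<\rho$ and $\delta,\eta>0$. There are finitely many regular families $(\Gamma^i,U^i)$, with $d+1$ frequencies and width $\rho'$, such that the sets $\Gamma^i\subset\Gamma$ are disjoint and $|\Gamma\setminus\bigcup_i\Gamma^i|<\eta$. On $\Gamma^i$ we have $\|Z^i-Z\|_{\rho'}<\delta$, and the old frequencies $(\omega,m,\Omega)$ change by less than $\delta$.*

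*Proof.* Fix $\gamma_0$ as in Lemma 6.1, and let $\mathfrak T_0=\mathfrak T(U(\gamma_0))\ne0$. Fix $a$ so large that $\sigma_2$ has the sign of $-\mathfrak T_0$ and $|\sigma_2|\ge a^2|\mathfrak T_0|/4$. The next step may require $a$ to be larger still.

**Step 1. A non-degenerate seed.** For the seed, consider the formal series
$$
\mathcal W(\zeta,\varepsilon)=\mathrm{Wr}(1,\omega,m,\sigma).
$$
Up to sign, this is the Wronskian in (R4) for the enlarged frequency vector. We claim that the seed can be chosen with $\mathcal W\ne0$.

This is clear unless $\mathcal W(\zeta,0)\equiv0$. In that case (R4) implies that, as Taylor series, $r_a=c\cdot(1,\omega,m)$ for a constant vector $c$. Inverting the Wronskian matrix at $\gamma_0$ gives $|c|=O(e^{-2\rho a})$. Therefore
$$
\sigma-\tfrac12+c\cdot(1,\omega,m)=\varepsilon^2\varrho(\zeta)+O(\varepsilon^3),
$$
where $\varrho(0)=\sigma_2+c\cdot(0,\omega_2,m_2)$. By Proposition 6.2, $\varrho(0)\ne0$ for large $a$.

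Replace $\varepsilon$ by $\varepsilon w(\zeta)$, where $w=1+\vartheta\zeta^{d+2}$ with $\vartheta\in\mathbb R$. The result is again a seed, with the same $\sigma_2$. The $\varepsilon^2$ coefficient of its Wronskian is $\mathrm{Wr}(1,\omega,m,w^2\varrho)$. At $\zeta=0$ this is an affine function of $\vartheta$, with slope
$$
2(d+2)!\,\varrho(0)\,\mathrm{Wr}(1,\omega,m)(\gamma_0)\ne0 .
$$
So $\vartheta=0$ or $\vartheta=1$ proves the claim.

**Step 2. Property (R4).** Let $\mathcal P\ne0$ be the lowest homogeneous part of $\mathcal W$, of degree $n_1$. Apply Theorem 4.3 with $K>n_1+d+3$. By (a), the Wronskian of $U_\varepsilon$ on $I_\varepsilon$ equals
$$
\varepsilon^{n_1}\big(\mathcal P(\zeta/\varepsilon,1)+O(\varepsilon)\big).
$$
Remove from $\Gamma_\varepsilon$ the points where $|\mathcal P(\zeta/\varepsilon,1)|<\varepsilon^{1/2}$. They form a proportion $o(1)$ of $I_\varepsilon$, and (R4) holds on what remains.

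**Step 3. Property (R5).** By (R5) for $U$ and by Lemma 6.1(i), the only divisors (D0) that can vanish at the base point are the trivial ones. For $U_\varepsilon$ these equal $ik'(\frac12-\sigma)$. In (5.1) they affect only the two indices $\pm\ell_*$ corresponding to $e^{\pm i\psi}$, for which $\Delta_{\pm\ell_*}=\pm\sigma$.

Suppose first that $r_a(\gamma_0)\ne0$. Then Theorem 4.3(b) applies to all divisors (D0). By dominated convergence, $\mathfrak T(U_\varepsilon)\to\mathfrak T_0$ uniformly on $\Gamma_\varepsilon$.

Otherwise $r_a$ is flat at $\gamma_0$, and Theorem 4.3(a) gives
$$
\sigma=\tfrac12+\varepsilon^2\sigma_2+O(\varepsilon^3)\quad\text{on }I_\varepsilon .
$$
So the trivial divisors are nonzero for small $\varepsilon$, and the Diophantine bounds in (R5) hold. Moreover $\frac14-\sigma^2$ has the sign of $-\sigma_2$, which is the sign of $\mathfrak T_0$. Thus the two terms
$$
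\frac{|b_{\pm\ell_*}|^2}{\frac14-\sigma^2}
$$
are zero or have the sign of $\mathfrak T_0$. The rest of (5.1) tends to $\mathfrak T_0$, as before.

In both cases $|\mathfrak T(U_\varepsilon)|\ge|\mathfrak T_0|/2$ for small $\varepsilon$. Property (R6) follows from Remark 5.2.

**Step 4. Covering.** For almost every $\gamma_0\in\Gamma$ and all small $\varepsilon$, we have obtained a regular family on a compact subset of $I_\varepsilon$ of relative measure $1-o(1)$. It is $O(\varepsilon)$-close to $U$.

Retain only those intervals for which the distance to $U$ is less than $\delta$ and the relative loss is less than a given $\eta'>0$. They form a Vitali cover of almost all of $\Gamma$. Choose finitely many disjoint ones that cover $\Gamma$ up to measure $\eta/2$, and intersect their parameter sets with $\Gamma$. The intervals lie in a fixed bounded set, so a small $\eta'$ gives the result. ∎

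## 7. Proof of Theorem 1.2

Set $\rho=\rho_*/4$. Let $Z$ be close to $Z_\gamma$ in $\mathcal A_{\rho_*/2}$. The real linear map that sends $Z_\gamma(\theta)$ to $e^{i\theta}$ sends $Z(\theta)$ to $(1+2\xi(\vartheta))^{1/2}e^{i\vartheta}$, where $\vartheta-\theta$ is small and analytic. Inverting $\theta\mapsto\vartheta$ shows that $Z\mapsto\xi$ is an analytic map into $\mathcal A_\rho$. Its differential at $Z_\gamma$ is $h\mapsto q$. This holds both for fixed real $\varphi$ and for functions of $(\varphi,\theta)$. Reversible $Z$ give even $\xi$.

**Proof of item 1.** Fix $\eta>0$. Let $B_\varepsilon$ be the set of $\gamma_0\in[\gamma_1,\gamma_2]$ such that, for every $\varepsilon'\le\varepsilon$, Proposition 5.4 provides a family satisfying
$$
|\Gamma_{\varepsilon'}|\ge(1-\eta)|I_{\varepsilon'}|,\qquad\|Z_{\varepsilon'}-Z_\gamma\|_{3\rho_*/4}\le(\varepsilon')^{1/2},
$$
together with (1.3) for $\varepsilon'$. As $\varepsilon\downarrow0$, the sets $B_\varepsilon$ increase to a set of full measure. So their outer measures $|B_\varepsilon|^*$ tend to $\gamma_2-\gamma_1$.

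Take a maximal $\varepsilon$-separated subset of $B_\varepsilon$. It has at most $1+(\gamma_2-\gamma_1)/\varepsilon$ points, and the intervals $I_\varepsilon$ centered at these points cover $B_\varepsilon$. The union of the corresponding sets $\Gamma_\varepsilon$, intersected with $[\gamma_1,\gamma_2]$, has measure at least
$$
|B_\varepsilon|^*-2\eta(\gamma_2-\gamma_1+\varepsilon).
$$
Let $\eta$ tend to zero slowly with $\varepsilon$. This gives sets $\mathcal G_\varepsilon$ of asymptotically full measure, each covered by finitely many regular families. To each $\gamma\in\mathcal G_\varepsilon$ we assign one of these families, and item 1 follows.

The area and the angular momentum are conserved along an orbit that is dense in the torus. Hence they are independent of $\varphi$, and by (2.1) they equal those of $D_\gamma$.

**Proof of item 2.** Let $(\Gamma,U)$ be one of the regular families just used, and let $\delta,\eta>0$. Apply Proposition 6.3 repeatedly, keeping all widths above $\rho_*/2$. At stage $n\ge1$, allow a total loss of measure $2^{-n}\eta$ and a change of size $\delta_n$.

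After each stage there are finitely many families, each defined on a compact set. The following quantities therefore have a positive minimum over these families:

* the norms $\|\mathsf f_i\|$ for the angles already present;
* the numbers $|k\cdot\omega|$ with $0<|k|\le n$.

Choose the subsequent $\delta_{n'}$ so small that all later changes together reduce these quantities by less than one half. Require also that $\sum_n\delta_n$ is small enough for the estimate in item 2, and small enough to keep $Z$ close to $Z_\gamma$.

The parameters that survive every stage form a compact set of measure at least $|\Gamma|-\eta$. Fix one of them. The functions $Z^{(n)}$ converge, uniformly for real $\varphi$, to a continuous map
$$
Z^\infty:\mathbb T^{\mathbb S}\times\mathbb T^{\mathbb N}\to\mathcal A_{\rho_*/2}(\mathbb T).
$$
The numbers $m^{(n)}$, $\Omega^{(n)}$ and each component of $\omega^{(n)}$ also converge. By the choice of the $\delta_n$, the limit $\omega^\infty$ is rationally independent, and $\mathsf f_i(Z^\infty)\ne0$ for every $i$.

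For any $\varphi$, the solutions
$$
e^{i\Omega^{(n)}t}Z^{(n)}(\varphi+\omega^{(n)}t,\ \theta+m^{(n)}t)
$$
of (1.2) converge in $C^2(\mathbb T)$, locally uniformly in $t$. Passing to the limit in the time-integrated equation shows that the limit solves (1.2). It has the same area and angular momentum. Let $\xi^\infty$ be the radial deformation of $Z^\infty$, and let $D(\varphi)$ be the corresponding domain.

We next prove injectivity. Suppose that $D(\varphi^0)=D(\varphi^0+\mathsf s)$. By Yudovich's uniqueness theorem,
$$
D(\varphi^0+\omega^\infty t)=D(\varphi^0+\mathsf s+\omega^\infty t)\qquad\text{for all }t.
$$
The orbit is dense, so $D(\varphi)=D(\varphi+\mathsf s)$ for all $\varphi$. If $\mathsf s_j=0$ for all $j<i$, this implies $\mathsf f_i=e^{i\mathsf s_i}\mathsf f_i$, and hence $\mathsf s_i=0$. By induction, $\mathsf s=0$.

Since $\mathsf f_i\ne0$, the map $\varphi\mapsto\mathbf 1_{D(\varphi)}\in L^1(\mathbb R^2)$ has a nonzero Fourier coefficient at some index $k^{(i)}$ whose last nonzero entry is $k_i^{(i)}=1$. The numbers $k^{(i)}\cdot\omega^\infty$ are rationally independent, and they belong to the Bohr spectrum of $t\mapsto\mathbf 1_{D(\varphi+\omega^\infty t)}$. The spectrum of a quasi-periodic function lies in a finitely generated group, so this function is not quasi-periodic. A uniform rotation takes quasi-periodic patches to quasi-periodic patches. The same conclusion therefore holds in every uniformly rotating frame.

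Finally, $\eta$ was arbitrary. So for each fixed $\delta$, the conclusion holds for almost every $\gamma\in\Gamma$. Take $\delta=1/n$ for $n\in\mathbb N$, and remove the resulting null sets from $\mathcal G_\varepsilon$. This completes the proof of Theorem 1.2, and hence of Theorem 1.1. ∎
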